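# A BOHR CONVOLUTION METHOD FOR GENERIC GLOBAL UNIQUENESS AND STABILITY IN ACOUSTIC BACKSCATTERING

Claude

*Autonomous unpublished manuscript*

We study the recovery of a sound speed in $\mathbf R^n$, $n\ge2$, from backscattering data produced by plane waves or by point sources. Uniqueness was known for speeds close to a constant. We work in the class of smooth speeds whose rays form no caustics, with no smallness assumption. Every speed outside an exceptional set of infinite codimension is shown to be determined by its data among all speeds of the class. A generic speed also satisfies a global Lipschitz stability estimate under a priori bounds. The proofs adapt the Bohr convolution formula of Malliavin and Mancino, which here extracts transmission travel times from echoes.

*AMS subject classifications.* Primary 35R30, 35P25; secondary 42B10, 53C65.

*Key words and phrases.* Inverse backscattering, sound speed, Bohr convolution, co-volatility, boundary rigidity.

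**1. Introduction.** Sonar, ultrasound and zero-offset seismic surveys emit a wave and record the echo at the place of emission. At wave number $k$, the field in a medium with sound speed $c$ satisfies

$$\Delta u+k^2\nu u=0,\qquad \nu=c^{-2},\tag{1}$$

where the index $\nu$ equals $1$ outside a ball. The echo is a function of $k$ and of the direction or position of the source. It therefore depends on $n$ variables, as $\nu$ does. The *inverse backscattering problem* asks whether it determines $\nu$.

Stefanov and Uhlmann [20] proved uniqueness in $\mathbf R^3$ for speeds close to a constant. Even dimensions are treated in [23], and Hölder stability near a constant is obtained in [21]. The recent paper [8] describes the general question as a long-standing open problem and answers it for polynomial perturbations of degree at most one. For the Schrödinger equation, where the unknown is a lower order term, local uniqueness holds near a generic potential [5, 12, 19]. Global uniqueness holds there under control of angular derivatives [17, 18]. For (1), we know of no published generic result, even a local one, away from constant speeds. Three obstacles stand in the way.

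*First*, the rays depend on the unknown. The linearized map is a Fourier integral operator whose phase moves with $\nu$, so the analytic Fredholm theory used for potentials is unavailable.

*Second*, the classical analysis of the linearized map [1, 16] inverts it only up to a smoothing operator, which leaves room for a kernel.

*Third*, local arguments say nothing about a distant speed with the same data. Travel times across the medium would identify the speed globally, but the transmitted wave is never recorded.

We approach these obstacles with an idea from volatility estimation. Malliavin and Mancino [11] showed that the Bohr convolution of the Fourier coefficients of two return processes is the Fourier transform of their co-volatility. Averaged products at neighboring high frequencies thus locate the oscillations of a signal, while its regular part drops out. We prove a version of this identity for echoes.

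A real perturbation of $\nu$ that oscillates in a direction $\omega$ also oscillates in the direction $-\omega$, so it is heard from both ends of a ray. The Bohr convolution of its echo gives the two ends and the two travel times. It follows that the *range* of the linearized map at $\nu$ determines $\nu$. Hence a coincidence between the data of two different speeds is destroyed by almost every perturbation of one of them. Within the class of smooth speeds without caustics, we obtain the following results.

- Outside a set of infinite codimension, a speed is determined by its data among all speeds of the class (Theorem 3.3 and Corollary 3.4).
- The linearized map is injective on an open dense set (Theorem 4.2).
- A generic speed satisfies a global Lipschitz estimate (Theorem 4.3).

We do not prove that the exceptional set is empty, and both speeds being compared must belong to the class.

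Several ingredients come from earlier work. The deterministic counterpart of the co-volatility is the H-measure of Tartar [22] and Gérard [7]. Our identity expresses the way such measures transform under Fourier integral operators, and its proof uses Kuranishi's change of variables. Frequency averages of echoes were used in [3, 10] to find the local strength of a random potential. The control of nonlinear remainders by interpolation follows [21]. To our knowledge, the new step is the recovery of travel times from the range of the linearized map, together with its consequences.

Section 2 states the convolution identity. Section 3 deals with uniqueness and Section 4 with stability. Section 5 contains closing comments, and all proofs are collected in Section 6.

**2. Bohr convolution of backscattered waves.** Fix $R>1$. Let $B_R$ be the open ball of radius $R$ about the origin, $B=B_1$, and $\mathbb S$ the unit sphere. We use three real vector spaces:

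- $\mathcal V$, the Fréchet space of real smooth functions on $\mathbf R^n$ supported in $\overline B$;
- $E$, the real functions in $L^2(B)$, with norm $\|\cdot\|$;
- $Y$, the complex functions in $L^2(\{|\zeta|\ge1\})$.

Elements of $E$ and $Y$ are extended by zero. An *index* is a positive function $\nu\in1+\mathcal V$. Convergence of indices is always meant in $C^\infty$.

Let $G_k$ be the outgoing fundamental solution of $-\Delta-k^2$. Sources are labeled by $p\in\mathbb S$, and we fix one of the two families of incident fields

$$u^0=e^{ikp\cdot x}\quad\text{(plane waves)},\qquad u^0=k^{(3-n)/2}G_k(x-Rp)\quad\text{(point sources)}.$$

The total field is the unique solution of $u_\nu=u^0+k^2G_k*((\nu-1)u_\nu)$. With $\zeta=2kp$, put

$$A_\nu(\zeta)=\int(\nu-1)\,u^0u_\nu\,dx,\qquad T_\nu h(\zeta)=\int h\,u_\nu^2\,dx,\qquad|\zeta|\ge1.\tag{2}$$

Up to a known factor, $A_\nu$ is the far field in the direction $-p$, or the scattered field at the source $Rp$. We call it the *backscattering data*. The operator $T_\nu$ is its derivative with respect to $\nu$.

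A *ray* is a unit speed geodesic of the metric $\nu|dx|^2$. The rays of a point source leave $Rp$ at time $0$. The rays $\gamma_{p,z}$ of a plane wave satisfy $\gamma_{p,z}(t)=z+tp$ for $t\le-1$, where $z\perp p$. An index is *admissible* if it satisfies the following assumption.

(H) (i) The metric $\nu|dx|^2$ is *simple* on $\overline{B_R}$: the boundary is strictly convex, no geodesic is trapped, and there are no conjugate points.

(ii) In the case of plane waves only: for each $p$, the map $(z,t)\mapsto\gamma_{p,z}(t)$ is a diffeomorphism from the preimage of $\overline{B_R}$ onto $\overline{B_R}$.

The admissible indices form an open set $\mathcal A\subset1+\mathcal V$ containing $1$. For $\nu\in\mathcal A$ the metric is also simple on $\overline B$. In a simple manifold, two points are joined by exactly one geodesic, and it is minimizing [15].

Let $\varphi(x,p)$ be the time at which the ray from the source $p$ reaches $x$. By the inverse function theorem, $\varphi\in C^\infty(B_R\times\mathbb S)$ depends continuously on $\nu$, and smoothly on $\varepsilon$ along a line $\nu+\varepsilon g$. It satisfies $|\nabla_x\varphi|^2=\nu$.

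For fixed $x$, the direction $\omega=\nabla_x\varphi/\sqrt\nu$ is a smooth function of $p$. This function has a smooth inverse $p(x,\omega)$, obtained by following the ray backward. Consequently

$$\Phi(x,\zeta):=|\zeta|\,\varphi(x,\zeta/|\zeta|)$$

has the property that $\zeta\mapsto\nabla_x\Phi$ is a diffeomorphism of $\mathbf R^n\setminus0$. We denote the modulus of its Jacobian by $J(x,p)>0$. Define

$$y(x,p)=\nabla_\zeta\Phi=\varphi\,p+\nabla_p\varphi,\qquad Z_\nu(x,\omega)=(y(x,p),p)\quad\text{with }p=p(x,\omega).$$

Differentiating the eikonal equation in $p$ shows that $\nabla_p\varphi$ is constant along rays. For a plane wave it equals $z$. For a point source it equals $-R$ times the component orthogonal to $p$ of the initial direction. In both cases,

$$Z_\nu(x,\omega)\ \text{encodes the source, the initial line and the arrival time of the ray through }(x,\omega),\tag{3}$$

by a rule that does not depend on $\nu$. In particular, $Z_\nu$ and each map $x\mapsto y(x,p)$ are injective.

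The first lemma is classical geometrical optics, with the uniformity that we need.

LEMMA 2.1. *For every $M$ there is a finite sum $a=\sum_{l=0}^Nk^{-l}a_l(x,p)$, with $a_l\in C^\infty(B_R\times\mathbb S)$ and $a_0$ nowhere zero, such that*

$$\sup_{\overline B}|u_\nu-e^{ik\varphi}a|\le Ck^{-M},\qquad k\ge\tfrac12,\quad p\in\mathbb S,$$

*uniformly for $\nu$ in a compact subset of $\mathcal A$. The $a_l$ depend continuously on $\nu$, and smoothly along lines.*

Let $D=(D_j)$ and $D'=(D_j')$ be bounded sequences in $L^2(\mathbf R^n)$, and let $\psi\in C^\infty(\mathbb S)$. We define their *Bohr convolution* by

$$(D*_\psi D')(\eta)=\lim_{j\to\infty}\frac1{(2\pi)^n}\int\psi\Big(\frac{\zeta}{|\zeta|}\Big)D_j(\zeta+\eta)\,\overline{D'_j(\zeta)}\,d\zeta,\tag{4}$$

when the limit exists. By the Cauchy–Schwarz inequality, terms that tend to zero in $L^2$ do not affect it. They play the part of the drift in [11].

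Write $\hat h(\xi)=\int e^{i\xi\cdot x}h\,dx$. A *null sequence* is a sequence tending weakly to zero in $E$. By [7, 22], for null sequences $h,h'$ there are a subsequence and a finite complex measure $\mu_{h,h'}$ on $\overline B\times\mathbb S$ such that

$$(\hat h*_\psi\hat h')(\eta)=\int e^{i\eta\cdot x}\psi(\omega)\,d\mu_{h,h'}(x,\omega)\qquad\text{for all }\eta,\psi.\tag{5}$$

We call $\mu_{h,h'}$ the *co-volatility*, and pass to such subsequences without comment. The formula of [11] is the periodic analogue of (5) in which $h_j$ is the $j$th Fourier partial sum of the returns, divided by $\sqrt{2j+1}$.

The measure $\mu_{h,h}$ is nonnegative and has mass $\lim\|h_j\|^2$. Since the functions are real, the substitution $\zeta\mapsto-\zeta$ gives

$$\mu_{h,h'}(dx,-d\omega)=\overline{\mu_{h,h'}(dx,d\omega)}.\tag{6}$$

An *amplitude* is a finite sum $b=\sum_{l\ge0}|\zeta|^{-l}b_l(x,p)$ with smooth coefficients. Convergence of amplitudes means $C^\infty$ convergence of a fixed number of coefficients. Set

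$$F_\nu[b]h(\zeta)=\int e^{i\Phi(x,\zeta)}b(x,\zeta)h(x)\,dx,\qquad|\zeta|\ge1.$$

All our results rest on identity (7) below.

THEOREM 2.2. *Let $\nu_j\to\nu$ in $\mathcal A$, and let $b^{(j)}\to b$ and $b'^{(j)}\to b'$ be amplitudes. The operators $F_{\nu_j}[b^{(j)}]:E\to Y$ are uniformly bounded. If $h,h'$ are null sequences, then $D_j=F_{\nu_j}[b^{(j)}]h_j$ and $D_j'=F_{\nu_j}[b'^{(j)}]h_j'$ satisfy*

$$(D*_\psi D')(\eta)=\int e^{i\eta\cdot y}\,\psi(p)\,\frac{b_0\overline{b_0'}}{J}(x,p)\,d\mu_{h,h'}(x,\omega),\qquad(y,p)=Z_\nu(x,\omega).\tag{7}$$

*Both statements remain true if either family of operators, or both, is replaced by $T_{\nu_j}$, with leading coefficient $a_0^2$.*

Thus the Bohr convolution of two echoes is the Fourier transform of the weighted co-volatility, transported by $Z_\nu$. The value at $\eta=0$ already gives an estimate that is uniform in the index.

COROLLARY 2.3. *For $\nu\in\mathcal A$, the operator $T_\nu:E\to Y$ has closed range, and its kernel is a finite-dimensional subspace of $\mathcal V$. If $\Pi_\nu$ is the orthogonal projection onto this kernel, there is $C$ such that*

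$$\|f\|\le C\big(\|T_{\nu'}f\|_Y+\|\Pi_\nu f\|\big)\tag{8}$$

*for all $f\in E$ and all $\nu'$ in a neighborhood of $\nu$.*

**3. Global uniqueness.** We use two classical theorems, due to Mukhometov and Romanov [13, 14]; see also [4, 15].

(M1) Two smooth simple metrics $\nu|dx|^2$ and $\tilde\nu|dx|^2$ on $\overline B$ with the same distances between boundary points are equal.

(M2) A smooth function on a simple manifold vanishes if its integral over every geodesic joining two boundary points is zero.

The next theorem says that the range of $T_\nu$ determines $\nu$, even if finitely many directions are discarded.

THEOREM 3.1. *Let $\nu,\tilde\nu\in\mathcal A$ with $\nu\ne\tilde\nu$. Then the closed subspace $\mathcal K=\{h\in E:T_\nu h\in T_{\tilde\nu}E\}$ has infinite codimension in $E$.*

To pass to the nonlinear problem we need a bound on the remainder.

LEMMA 3.2. *Let $\nu_j$ and $\nu_j'$ converge to the same element of $\mathcal A$, and put $h_j=\nu_j'-\nu_j$. For large $j$,*

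$$\|A_{\nu_j'}-A_{\nu_j}-T_{\nu_j}h_j\|_Y\le C\|h_j\|^{5/4}.$$

Define the *exceptional set*

$$\mathcal E=\{\nu\in\mathcal A:\ A_{\tilde\nu}=A_\nu\text{ for some }\tilde\nu\in\mathcal A,\ \tilde\nu\ne\nu\}.$$

No bound on $\tilde\nu$, and no closeness to $\nu$, is required here. Our main result is that $\mathcal E$ has infinite codimension, in the following sense.

THEOREM 3.3. *Let $q\ge1$ be an integer, and let $\mathcal H\subset\mathcal V$ be a subspace that is dense in $E$. Then $\mathcal E$ is a countable union of Souslin sets $\mathcal E_i$ with the following property. There are $d_i\ge0$ and a subspace $L_i\subset\mathcal H$ of dimension $d_i+q$ such that every translate of $L_i$ meets $\mathcal E_i$ in a Lipschitz image of a bounded subset of $\mathbf R^{d_i}$.*

COROLLARY 3.4. (i) *The set $\mathcal E$ is meager. Hence there is a dense $G_\delta$ subset of $\mathcal A$ whose elements are determined by their backscattering data among all admissible indices.*

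(ii) *If $X$ is a Gaussian random element of $\mathcal V$ whose Cameron–Martin space is dense in $E$, then $P(1+X\in\mathcal E)=0$.*

REMARK 3.5. The function $A_\nu$ is real analytic in $(k,p)$. These statements therefore hold for data given on any nonempty open set of wave numbers and sources.

**4. Stability.** Let $\mathcal A_0$ be the set of $\nu\in\mathcal A$ for which $T_\nu$ is injective. To remove a kernel by perturbation, we study the second derivative

$$Q_\nu(g,h)(\zeta)=\partial_\varepsilon\,T_{\nu+\varepsilon g}h(\zeta)\big|_{\varepsilon=0},\qquad g,h\in\mathcal V.$$

LEMMA 4.1. *We have $Q_\nu(g,h)=Q_\nu(h,g)$. Let $b=a^2$, where $a$ is given by Lemma 2.1 with $M=2n+2$, and let a dot denote the derivative in the direction $g$. Then*

$$Q_\nu(g,h)(\zeta)=\int e^{i\Phi}\big(i|\zeta|\dot\varphi\,b+\dot b\big)h\,dx+O(|\zeta|^{-n}\|h\|).\tag{9}$$

*The error is uniform when $\nu$ is replaced by $\nu+tg$ with $t$ small. Moreover, $\dot\varphi(x,p)$ is the integral of $g/(2\nu)$ along the ray from $p$ to $x$.*

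THEOREM 4.2. *The set $\mathcal A_0$ is open and dense in $\mathcal A$.*

The proof of Theorem 3.1 uses the volatility of one sequence at a time. That of Theorem 4.2 needs the co-volatility of two different sequences.

THEOREM 4.3. (i) *Every $\nu\in\mathcal A_0$ has a neighborhood in which $\|\nu'-\nu''\|\le C\|A_{\nu'}-A_{\nu''}\|_Y$.*

(ii) *Let $\nu$ belong to the residual set $\mathcal A_0\setminus\mathcal E$. For every compact $K\subset\mathcal A$ there is $C$ such that*

$$\|\nu-\tilde\nu\|\le C\,\|A_\nu-A_{\tilde\nu}\|_Y\qquad\text{for all }\tilde\nu\in K.\tag{10}$$

*The right-hand side is allowed to be infinite.*

**5. Conclusions.** In the absence of caustics, backscattering data determine a generic smooth sound speed globally and stably, in every dimension $n\ge2$. The mechanism is that each oscillation of the medium is heard twice, and the Bohr convolution pairs the two echoes. Two questions remain open: whether $\mathcal E$ is empty, and whether (H) can be dropped. When caustics are present, a wave can return along a ray different from the one by which it arrived, and (7) no longer describes the whole echo.

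**6. Proofs.** Let $\mathcal R_\nu$ be the outgoing inverse of $-\Delta-k^2\nu$, so that $\mathcal R_1$ is convolution with $G_k$. It is symmetric for the pairing $\langle f,g\rangle=\int fg$. For fixed $\zeta$, the integral equation for $u_\nu$ is invertible in $C(\overline B)$, so $u_\nu\in C(\overline B)$ depends smoothly on $\nu$. We have the standard identities

$$u_{\nu'}-u_\nu=k^2\mathcal R_{\nu'}\big((\nu'-\nu)u_\nu\big),\qquad A_{\nu'}-A_\nu=\int(\nu'-\nu)u_\nu u_{\nu'}\,dx.\tag{11}$$

For the second, substitute $u^0=u_\nu-k^2\mathcal R_1((\nu-1)u_\nu)$ in $A_{\nu'}$, and the corresponding expression with $\nu'$ in $A_\nu$. The terms containing $\mathcal R_1$ cancel by symmetry.

We also use the nontrapping resolvent estimate. For $\nu$ in a compact subset of $\mathcal A$ and $f$ supported in $B_R$,

$$\|\mathcal R_\nu f\|_{L^2(B_R)}\le Ck^{-1}\|f\|_{L^2},\qquad k\ge\tfrac12.\tag{12}$$

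For large $k$ see [2], and [6] for local uniformity in the coefficient. On bounded intervals of $k$, the estimate follows from continuity and compactness.

PROOF OF LEMMA 2.1. By the asymptotics of Hankel functions, $G_k(x)=k^{(n-3)/2}e^{ik|x|}m(x,k)$. Here $m$ has an expansion in powers of $1/k$ with nonvanishing leading term, valid with all $x$-derivatives on compact subsets of $\mathbf R^n\setminus0$. Let $\varphi^0$ be the travel time for $\nu=1$. For both families of sources we thus have, locally in $B_R$,

$$u^0=e^{ik\varphi^0}\big(a^0+O(k^{-N-1})\big),\qquad a^0=\sum_{l\le N}k^{-l}a_l^0.$$

Let $U$ be the open set of pairs $(x,p)$ such that the ray from $p$ to $x$ misses $\overline B$. Such a ray is straight, so $U$ is independent of $\nu$ and $\varphi=\varphi^0$ on $U$. Define $a_l$ by integrating along rays the equations

$$(2\nabla\varphi\cdot\nabla+\Delta\varphi)a_l=i\Delta a_{l-1},\qquad a_{-1}=0,$$

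with $a_l=a_l^0$ on $U$, where the $a_l^0$ solve the same equations. These functions have the stated properties, and

$$(\Delta+k^2\nu)(e^{ik\varphi}a)=k^{-N}e^{ik\varphi}\Delta a_N.\tag{13}$$

Take $1<r<R$ and $\chi\in C_c^\infty(B_R)$ equal to $1$ near $\overline{B_r}$. The function $w=u_\nu-\chi e^{ik\varphi}a-(1-\chi)u^0$ is outgoing, and $w=\mathcal R_\nu(f+f')$ with

$$f=[\Delta,\chi]\big(e^{ik\varphi}a-e^{ik\varphi^0}a^0\big),\qquad\|f'\|_{L^2}=O(k^{-N}).$$

Both terms are supported in $B_R$.

The function $f$ vanishes outside the compact set $\Sigma=\{(x,p)\notin U:x\in\operatorname{supp}\nabla\chi\}$. At a point of $\Sigma$, the ray is a straight line that has left $\overline B$. Hence $x\cdot\nabla\varphi$ and $x\cdot\nabla\varphi^0$ are at least $\sqrt{r^2-1}$ there. Multiply both terms of $f$ by a cutoff equal to $1$ near $\Sigma$ and supported where these two quantities stay positive. This does not change $f$.

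For $x'\in B_r$, the integral defining $\mathcal R_1f(x')$ then has the phases $|x-x'|+\varphi$ and $|x-x'|+\varphi^0$. Their radial derivatives in $x$ are bounded below by a positive constant, because $|x|>r>|x'|$. Integration by parts gives $\mathcal R_1f=O(k^{-\infty})$ on $B_r$. Since

$$\mathcal R_\nu f=\mathcal R_1f+k^2\mathcal R_\nu\big((\nu-1)\mathcal R_1f\big),$$

estimate (12) yields $\|w\|_{L^2(B_r)}=O(k^{-N})$.

By (13) and interior elliptic estimates, $\|w\|_{H^{2s}(B)}=O(k^{2s-N})$ for each integer $s\ge0$. Take $2s>n/2$ and $N\ge M+2s$. All constants are uniform on compact subsets of $\mathcal A$. □

PROOF OF THEOREM 2.2. We may multiply the amplitudes by the cutoff $\chi(x)$ of the previous proof. On bounded sets of $\zeta$, the function $D_j$ is bounded by $C\|h_j\|$, and it tends to zero pointwise when $h$ is a null sequence. We may therefore insert in (4) a smooth factor $\rho(\zeta)$ that vanishes for $|\zeta|\le|\eta|+2$ and equals $1$ near infinity. The integral becomes

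$$\iiint e^{i(\Phi_j(x,\zeta)-\Phi_j(x',\zeta))}c_j(x,x',\zeta)\,h_j(x)h_j'(x')\,dx\,dx'\,d\zeta,\tag{14}$$

where

$$c_j=\rho(\zeta)\,\psi(\zeta/|\zeta|)\,e^{i(\Phi_j(x,\zeta+\eta)-\Phi_j(x,\zeta))}\,b^{(j)}(x,\zeta+\eta)\,\overline{b'^{(j)}(x',\zeta)}.$$

The functions $c_j$ are symbols of order zero, uniformly in $j$. As $j,|\zeta|\to\infty$, they approach $\psi(p)e^{i\eta\cdot y(x,p)}b_0(x,p)\overline{b_0'(x',p)}$.

To justify the manipulations below, insert a further factor $\kappa(\tau\zeta)$, with $0\le\kappa\in C_c^\infty$ equal to $1$ near $0$, and let $\tau\to0$ for fixed $j$. All bounds are uniform in $\tau$.

Split (14) by a smooth cutoff into a part supported in $|x-x'|\ge\delta/2$ and a part supported in $|x-x'|\le\delta$.

In the first part, the $\zeta$-gradient of the phase is $y_j(x,p)-y_j(x',p)$. By (3) and compactness, it is bounded away from zero. Integrating by parts in $\zeta$, we obtain kernels in $(x,x')$ that are bounded in $C^1$, hence relatively compact in $L^2(B\times B)$. This part is bounded by $C\|h_j\|\|h_j'\|$, and it tends to zero for null sequences.

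In the second part, write the phase as $(x-x')\cdot\xi$, where

$$\xi=\int_0^1\nabla_x\Phi_j(x'+t(x-x'),\zeta)\,dt.$$

For small $\delta$, the map $\zeta\mapsto\xi$ is a homogeneous diffeomorphism of $\mathbf R^n\setminus0$, uniformly in $j,x,x'$, because this holds for $x=x'$. In the variable $\xi$, the amplitude is a symbol $s_j(x,x',\xi)$ of order zero, uniformly in $j$, with compact support in $(x,x')$. As $j,|\xi|\to\infty$, it approaches uniformly a smooth function $s(x,x',\xi/|\xi|)$. For $x\in\overline B$, the value $s(x,x,\omega)$ is the integrand of (7).

Expand $s_j$ in a Fourier series:

$$s_j=\sum_{m,m'\in(\pi/R)\mathbf Z^n}s_{j,m,m'}(\xi)\,e^{im\cdot x-im'\cdot x'},\qquad|s_{j,m,m'}|\le\frac{C}{(1+|m|)^{n+1}(1+|m'|)^{n+1}}.$$

The second part of (14) equals

$$\sum_{m,m'}\int s_{j,m,m'}(\xi)\,\hat h_j(\xi+m)\,\overline{\hat h'_j(\xi+m')}\,d\xi.\tag{15}$$

By Plancherel's theorem, this is bounded by $C\|h_j\|\|h_j'\|$. Taking $\eta=0$, $\psi=1$ and $D'=D$ proves the uniform boundedness.

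For null sequences, $\hat h_j$ and $\hat h_j'$ tend to zero locally uniformly. After shifting $\xi$ by $m'$, we may therefore replace each coefficient in (15) by the corresponding coefficient $s_{m,m'}(\xi/|\xi|)$ of $s$. Each term is now a Bohr convolution of the form (5), with limit

$$(2\pi)^n\int s_{m,m'}(\omega)e^{i(m-m')\cdot x}\,d\mu_{h,h'}.$$

Summing by dominated convergence gives (7).

Finally, Lemma 2.1 shows that $(T_{\nu_j}-F_{\nu_j}[a^2])h_j$, with $a$ associated to $\nu_j$, is bounded by $C|\zeta|^{-n}\|h_j\|$. For a null sequence it tends to zero pointwise, and hence in $Y$. This proves the last assertion. □

PROOF OF COROLLARY 2.3. Let $\nu_j\to\nu$. For $f\in C_c^\infty(B)$, Lemma 2.1 and integration by parts give $|T_{\nu_j}f|\le C|\zeta|^{-n}$. Hence $T_{\nu_j}f\to T_\nu f$ in $Y$. By uniform boundedness, this extends to all $f\in E$.

Suppose that $f_j\rightharpoonup f$ and $T_{\nu_j}f_j\to0$ in $Y$. Since $T_{\nu_j}f_j\to T_\nu f$ pointwise, we have $T_\nu f=0$. Thus $h_j=f_j-f$ is a null sequence with $T_{\nu_j}h_j\to0$. Formula (7) with $\eta=0$ and $\psi=1$ gives

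$$\int|a_0|^4J^{-1}\,d\mu_{h,h}=0.$$

Therefore $\mu_{h,h}=0$, and $f_j\to f$ strongly.

Taking $\nu_j=\nu$, we see that the unit ball of $\ker T_\nu$ is compact, so the kernel has finite dimension. If (8) failed, there would be $\nu_j\to\nu$ and unit vectors $f_j$ with $T_{\nu_j}f_j\to0$ and $\Pi_\nu f_j\to0$. A subsequence would converge strongly to a unit vector that lies in the kernel and is orthogonal to it. This proves (8), and closedness of the range follows.

It remains to show that any $g\in\ker T_\nu$ is smooth. Given $M$, put $F=F_\nu[\chi a^2]$, regarded as an operator on $L^2(B_R)$. Lemma 2.1 gives $Fg=O(|\zeta|^{-M})$, so $F^*\rho Fg\in C^{M-n-1}$. The decomposition of (14) shows that $F^*\rho F$ is a pseudodifferential operator of order zero. It is elliptic near $\overline B$, with principal symbol $(2\pi)^n|a_0|^4/J$. Hence $g\in H^{M-n-1}(\mathbf R^n)$ for every large $M$. □

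In the next proofs we use a sequence with an explicit volatility. Fix $(x_0,\omega_0)\in B\times\mathbb S$ and a real $\theta\in C_c^\infty(\mathbf R^n)$ with $\int\theta^2=4$. For large $j$ set

$$e_j(x)=j^{n/4}\,\theta\big(\sqrt j\,(x-x_0)\big)\cos(j\omega_0\cdot x).$$

This is a null sequence whose supports shrink to $x_0$. Its Fourier transform consists of two parts of equal mass, concentrated at distance $O(\sqrt j)$ from $\pm j\omega_0$. Hence

$$\mu_{e,e}=\delta_{(x_0,\omega_0)}+\delta_{(x_0,-\omega_0)}.\tag{16}$$

PROOF OF THEOREM 3.1. The space $\mathcal K$ is closed by Corollary 2.3. Suppose that it has finite codimension. Take distinct points $z_+,z_-\in\partial B$. Let $(x_0,\omega_0)$ be an interior point, with its direction, of the $\nu$-geodesic from $z_+$ to $z_-$.

Let $h_j$ be the orthogonal projection of $e_j$ onto $\mathcal K$. Then $\|h_j-e_j\|\to0$, so $\mu_{h,h}$ is given by (16). Write

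$$T_\nu h_j=T_{\tilde\nu}g_j,\qquad g_j\in E,\quad\Pi_{\tilde\nu}g_j=0.$$

The $g_j$ are bounded by (8). Any weak limit lies in $\ker T_{\tilde\nu}$ and is orthogonal to it, so $g$ is a null sequence.

Compute the Bohr convolution of this common sequence of echoes with itself by (7), once for $\nu$ and once for $\tilde\nu$. The functions $e^{i\eta\cdot y}\psi(p)$ determine finite measures on $\mathbf R^n\times\mathbb S$. Therefore

$$(Z_\nu)_*\big(|a_0|^4J^{-1}\mu_{h,h}\big)=(Z_{\tilde\nu})_*\big(|\tilde a_0|^4\tilde J^{-1}\mu_{g,g}\big).$$

The two maps are injective and the weights are positive. Thus the support of $\mu_{g,g}$ consists of exactly two points. By (6), they have the form $(\tilde x,\pm\tilde\omega)$ with $\tilde x\in\overline B$. Choosing the sign of $\tilde\omega$, we get

$$Z_\nu(x_0,\pm\omega_0)=Z_{\tilde\nu}(\tilde x,\pm\tilde\omega).\tag{17}$$

The $\nu$-rays through $(x_0,\pm\omega_0)$ enter $\overline B$ at $z_\pm$ and reach $x_0$ after further times $t_\pm$. The $\nu$-distance between $z_+$ and $z_-$ is $t_++t_-$.

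By (3) and (17), the $\tilde\nu$-rays with the same initial lines also enter at $z_\pm$, and they reach $(\tilde x,\pm\tilde\omega)$ after the same times $t_\pm$. They arrive with opposite directions, so together they form a $\tilde\nu$-geodesic from $z_+$ to $z_-$ of length $t_++t_-$. It stays in $\overline B$, because a ray that leaves $\overline B$ never returns.

By simplicity, the two boundary distances agree. Since $z_\pm$ were arbitrary, (M1) gives $\nu=\tilde\nu$, a contradiction. □

PROOF OF LEMMA 3.2. By (11), the remainder equals

$$W_j=\int h_j\,u_{\nu_j}(u_{\nu_j'}-u_{\nu_j})\,dx.$$

The fields are bounded on $B$ by Lemma 2.1, so (11) and (12) give $|W_j|\le Ck\|h_j\|_\infty^2$.

Next insert the expansions of Lemma 2.1 with $M=2n+2$. The phases that occur are $\varphi_j+\varphi_j'$ and $2\varphi_j$, and their gradients are bounded away from zero for large $j$. Since $h_j\in\mathcal V$, we can integrate by parts $M$ times without boundary terms. This gives $|W_j|\le Ck^{-M}\|h_j\|_{C^M}$.

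The geometric mean of the two bounds yields $\|W_j\|_Y\le C\|h_j\|_{C^M}^{3/2}$. Finally,

$$\|h_j\|_{C^M}\le C\|h_j\|_{H^{M+n}}\le C\|h_j\|^{5/6}\,\|h_j\|_{H^{6(M+n)}}^{1/6},$$

and the last factor is bounded. □

PROOF OF THEOREM 3.3. Let $\mathcal P$ be the set of pairs of distinct admissible indices with equal data. It is a Borel subset of $\mathcal A\times\mathcal A$, and $\mathcal E$ is its first projection.

Fix $(\nu,\tilde\nu)\in\mathcal P$, and put $\Pi=\Pi_{\tilde\nu}$ and $d=\dim\ker T_{\tilde\nu}$. The image of $\mathcal H$ in $E/\mathcal K$ is dense, so it has infinite dimension by Theorem 3.1. Choose $L\subset\mathcal H$ of dimension $d+q$ with $L\cap\mathcal K=\{0\}$.

We claim that there are an open neighborhood $\mathcal N$ of $(\nu,\tilde\nu)$ and a constant $C$ such that

$$\|\nu'-\nu''\|\le C\,\|\Pi(\tilde\nu'-\tilde\nu'')\|\tag{18}$$

whenever $(\nu',\tilde\nu')$ and $(\nu'',\tilde\nu'')$ lie in $\mathcal P\cap\mathcal N$ and $\nu'-\nu''\in L$.

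Otherwise there are two sequences of such pairs, converging to $(\nu,\tilde\nu)$, that violate (18) with $C=j$. Put

$$\varepsilon_j=\|\nu_j'-\nu_j''\|+\|\tilde\nu_j'-\tilde\nu_j''\|,\qquad h_j=\frac{\nu_j'-\nu_j''}{\varepsilon_j},\qquad g_j=\frac{\tilde\nu_j'-\tilde\nu_j''}{\varepsilon_j}.$$

Then $\|h_j\|+\|g_j\|=1$ and $\Pi g_j\to0$. The data agree within each pair, so two applications of Lemma 3.2 give

$$\|T_{\nu_j''}h_j-T_{\tilde\nu_j''}g_j\|_Y\le C\varepsilon_j^{1/4}\to0.$$

Along a subsequence, $h_j\to h\in L$ and $g_j\rightharpoonup g$. Pointwise passage to the limit gives $T_\nu h=T_{\tilde\nu}g$. Thus $h\in L\cap\mathcal K$, and $h=0$. It follows that $T_{\tilde\nu_j''}g_j\to0$ in $Y$, and (8) gives $g_j\to0$. This contradicts the normalization and proves (18).

We may take $\mathcal N$ bounded in the $L^2(B)$ norms. The first projection of $\mathcal P\cap\mathcal N$ is a Souslin set. By (18), its intersection with a translate of $L$ is the image of the well-defined Lipschitz map $\Pi(\tilde\nu'-1)\mapsto\nu'$. The domain of this map is a bounded subset of $\ker T_{\tilde\nu}\cong\mathbf R^d$.

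Since $\mathcal P$ is a separable metric space, countably many of the neighborhoods $\mathcal N$ cover it. □

PROOF OF COROLLARY 3.4. Take $q=1$. Each slice of $\mathcal E_i$ parallel to $L_i$ has compact closure of Lebesgue measure zero, so it is also nowhere dense in that translate of $L_i$. Souslin sets have the Baire property and are universally measurable [9].

For (i), take $\mathcal H=\mathcal V$ and write $\mathcal V$ as the product of $L_i$ and a closed complement. The Kuratowski–Ulam theorem [9] states that a set with the Baire property in a product of Polish spaces is meager if all its slices are meager. Hence each $\mathcal E_i$ is meager, and so is $\mathcal E$.

For (ii), let $\mathcal H$ be the Cameron–Martin space. By Fubini's theorem,

$$\int_{L_i}P(1+X+h\in\mathcal E_i)\,dh=0,$$

so the integrand vanishes for some $h\in L_i$. The laws of $X+h$ and $X$ are equivalent, and therefore $P(1+X\in\mathcal E_i)=0$. □

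PROOF OF LEMMA 4.1. Write $u$ and $\mathcal R$ for the field and the resolvent of $\nu+\varepsilon g$. By (11),

$$\partial_\varepsilon u=k^2\mathcal R(gu),\qquad\partial_\varepsilon^2u=2k^4\mathcal R\big(g\,\mathcal R(gu)\big).$$

Thus $Q_\nu(g,h)=2k^2\langle hu_\nu,\mathcal R_\nu(gu_\nu)\rangle$, which is symmetric. By (12), the two derivatives are $O(k)$ and $O(k^2)$ in $L^2(B)$.

On a small interval of $\varepsilon$, the error $w=u-e^{ik\varphi}a$ therefore satisfies $\|w\|=O(k^{-2n-2})$ and $\|\partial_\varepsilon^2w\|=O(k^2)$. Taylor's formula with a step of order $k^{-n-2}$ gives $\|\partial_\varepsilon w\|=O(k^{-n})$. Hence

$$\partial_\varepsilon(u^2)=\partial_\varepsilon(e^{i\Phi}a^2)+O(k^{-n})\quad\text{in }L^2(B),$$

which is (9).

The eikonal equation gives $2\nabla\varphi\cdot\nabla\dot\varphi=g$. Rays have velocity $\nabla\varphi/\nu$, and $\dot\varphi=0$ before they enter $B$. This proves the last assertion. □

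PROOF OF THEOREM 4.2. By (8), $\Pi_\nu$ is injective on $\ker T_{\nu'}$ for $\nu'$ near $\nu$. The dimension of the kernel is therefore upper semicontinuous, and $\mathcal A_0$ is open.

In a given nonempty open subset of $\mathcal A$, choose $\nu$ at which this dimension is smallest. Then $\Pi_\nu:\ker T_{\nu'}\to\ker T_\nu$ is bijective for $\nu'$ near $\nu$. Let $g\in\ker T_\nu\subset\mathcal V$. We show that $g=0$.

Fix $h\in\mathcal V$. For small $\varepsilon$, take $g_\varepsilon\in\ker T_{\nu+\varepsilon h}$ with $\Pi_\nu g_\varepsilon=g$, and put $f_\varepsilon=(g-g_\varepsilon)/\varepsilon$. Then $\Pi_\nu f_\varepsilon=0$ and

$$T_{\nu+\varepsilon h}f_\varepsilon=\frac1\varepsilon\int_0^\varepsilon Q_{\nu+th}(h,g)\,dt.$$

Since $g$ is smooth, (9) and integration by parts bound the right-hand side by $C|\zeta|^{-n}$. It therefore converges in $Y$ to $Q_\nu(h,g)=Q_\nu(g,h)$. By (8), the $f_\varepsilon$ are bounded, and a weak limit $f\in E$ satisfies

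$$T_\nu f=Q_\nu(g,h),\qquad\Pi_\nu f=0.\tag{19}$$

Now fix $(x_0,\omega_0)\in B\times\mathbb S$, and let $f_j$ solve (19) for

$$h_j=j^{n/4-1}\,\theta\big(\sqrt j\,(x-x_0)\big)\sin(j\omega_0\cdot x).$$

We have $h_j\to0$ and $\nabla h_j-\omega_0e_j\to0$ in $L^2$. In (9), write $i|\zeta|e^{i\Phi}=\nu^{-1}\nabla\varphi\cdot\nabla e^{i\Phi}$ and integrate by parts once. The boundedness statement of Theorem 2.2 gives

$$T_\nu f_j=F_\nu[\beta b]\,e_j+o(1)\quad\text{in }Y,\qquad\beta=-\nu^{-1}(\omega_0\cdot\nabla\varphi)\,\dot\varphi.\tag{20}$$

The right-hand side tends weakly to zero. By (8) and $\Pi_\nu f_j=0$, the sequence $(f_j)$ is null.

Take the Bohr convolution of both sides of (20) with $(T_\nu e_j)$. By (7) and the injectivity of $Z_\nu$, we get $\mu_{f,e}=\beta\mu_{e,e}$. With $p_\pm=p(x_0,\pm\omega_0)$, formula (16) turns this into

$$\mu_{f,e}=\beta_+\delta_{(x_0,\omega_0)}+\beta_-\delta_{(x_0,-\omega_0)},\qquad\beta_\pm=\mp\,\nu(x_0)^{-1/2}\,\dot\varphi(x_0,p_\pm).$$

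The numbers $\beta_\pm$ are real, so (6) forces $\beta_+=\beta_-$. That is,

$$\dot\varphi(x_0,p_+)+\dot\varphi(x_0,p_-)=0.$$

By Lemma 4.1, the left-hand side is the integral of $g/(2\nu)$ over the whole geodesic through $(x_0,\omega_0)$. This geodesic was arbitrary, so (M2) gives $g=0$. □

PROOF OF THEOREM 4.3. If (i) failed, there would be $\nu_j,\nu_j'\to\nu$ such that $h_j=\nu_j'-\nu_j$ satisfies $\|h_j\|>j\|A_{\nu_j'}-A_{\nu_j}\|_Y$. Since $\Pi_\nu=0$, estimate (8) and Lemma 3.2 would give

$$\|h_j\|\le Cj^{-1}\|h_j\|+C\|h_j\|^{5/4}.$$

This is impossible for large $j$, because $0<\|h_j\|\to0$.

If (10) failed, there would be $\tilde\nu_j\in K$ with $\|\nu-\tilde\nu_j\|>j\|A_\nu-A_{\tilde\nu_j}\|_Y$. A subsequence converges to some $\tilde\nu\in K$. The data converge pointwise, so Fatou's lemma gives $A_{\tilde\nu}=A_\nu$. Since $\nu\notin\mathcal E$, we have $\tilde\nu=\nu$, which contradicts (i). □
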